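\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{app}{}[section]
\def\PP{{\mathbb P}}
\def\pl{{{\mathbb P}^1}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\newcommand{\fl}[1]{\left\lfloor #1\right\rfloor}
\begin{document}

\begin{center}
{\LARGE\bf Surfaces of Degree $d$ with\\[4pt]
Asymptotically $\frac{7}{16}d^3$ Nodes\\}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\varphi$ be a rational function of degree $d$ on $\pl$, and regard $\PP^n$
as the $n$-th symmetric power of $\pl$. The product
$\varphi(x_1)\cdots\varphi(x_n)$ defines a pencil of hypersurfaces of degree $d$
whose critical values are products of critical values of $\varphi$. Placing the
latter at zero and at the cube roots of unity, we obtain for every $d$ a nodal
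surface of degree $d$ in $\PP^3$ with $\frac{7}{16}d^3+O(d^2)$ nodes. Hence
Chmutov's lower bound $\frac{5}{12}d^3$ of 1992 for the maximal number of nodes
is not asymptotically sharp, and Miyaoka's upper bound $\frac49d^3$ is sharp up
to the factor $\frac{63}{64}$. The same pencils raise the lower bound for nodal
threefolds in $\PP^4$ from $\frac{7}{18}d^4$ to $\frac{5}{12}d^4$, and improve
Labs' bound for surfaces with $A_j$-singularities when $j=3$ or $j\geq 6$.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}
The question of how many nodes a surface of given degree can have goes back to
the work of Cayley and Kummer on cubics and quartics. We work over $\C$. A
hypersurface is called nodal if all its singular points are ordinary double
points, and we denote by $\mu_n(d)$ the largest number of singular points of a
nodal hypersurface of degree $d$ in $\PP^n$. For $d=3,4,5,6$ the number
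$\mu_3(d)$ equals $4,16,31,65$ (see \cite{bea}, \cite{bar}, \cite{jaru} for the
last two values). For large $d$ the best upper bound is due to Y.~Miyaoka
\cite{miy}:
\begin{equation}
\label{miyaoka}
\mu_3(d)\leq \frac49\, d(d-1)^2 .
\end{equation}

On the side of constructions, B.~Segre \cite{seg} used the surfaces
$\ell_1\cdots\ell_d=Q^2$, where the $\ell_i$ are linear forms and $Q$ is a form of
degree $\frac d2$. They have about $\frac14d^3$ nodes, at the points
$\ell_i=\ell_j=Q=0$. S.~V.~Chmutov \cite{chm} took the sum of a Chebyshev
polynomial in one variable and a folding polynomial in two variables, normalized
so that their critical values match, and obtained about $\frac{5}{12}d^3$ nodes.
Together with a refinement by J.~G.~Escudero \cite{esc} for $d$ divisible by three,
this gives
\begin{equation}
\label{chmutov}
\mu_3(d)\geq \fl{\frac d2}\binom d2+
\fl{\frac{d-1}{2}}\left\lceil\frac{(d-1)(d-2)}{3}\right\rceil .
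\end{equation}
Better examples are known in several low degrees, among them W.~Barth's surface of
degree $10$ with $345$ nodes \cite{bar} and A.~Sarti's surface of degree $12$ with
$600$ nodes \cite{sar}. To our knowledge, however, it has been open since 1992
whether the coefficient $\frac5{12}$ can be increased. In $\PP^4$ Chmutov's method
gives about $\frac7{18}d^4$ nodes, and A.~N.~Varchenko's spectral bound \cite{var}
is about $\frac{11}{24}d^4$. The history of the problem is told in the thesis of
O.~Labs \cite{lab1}.

The main result of this article is the inequality
\[
\mu_3(d)\geq \frac{7}{16}d^3-O(d^2).
\]
Since $\frac5{12}=\frac{60}{144}$, $\frac7{16}=\frac{63}{144}$ and
$\frac49=\frac{64}{144}$, it removes three quarters of the asymptotic gap between
(\ref{miyaoka}) and (\ref{chmutov}). We do not close the remaining quarter, so the
exact asymptotics of $\mu_3(d)$ is still unknown. The nodes of our surfaces are
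counted exactly, and their number exceeds (\ref{chmutov}) for all $d\geq 10$. For
$d=11$ and for all $d\geq 13$ it is larger than in any example known to us.

We also prove that $\mu_4(d)\geq\frac5{12}d^4-O(d^3)$. Finally, we consider surfaces
whose singular points are of type $A_j$, that is, of the form $u^2+v^2+w^{j+1}=0$.
Labs \cite{lab2} constructed surfaces with about $\frac{3j+2}{6j(j+1)}d^3$ such
points, and we increase this coefficient for $j=3$ and for all $j\geq 6$.

{\bf Where the coefficient $\frac7{16}$ comes from:} Think of a point of $\PP^3$ as an
unordered triple of points of $\pl$. For a rational function $\varphi$ of degree
$d$ the equation
\begin{equation}
\label{surface}
\varphi(x_1)\varphi(x_2)\varphi(x_3)=1
\end{equation}
defines a surface of degree $d$. One can choose $\varphi$ with four prescribed
critical values and about $\frac d2$ critical points over each of them. If one of the
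values is $0$, then (\ref{surface}) has essentially Segre's form, and this accounts for
$\frac14d^3$ nodes. If the other three are the cube roots of unity, then one third of
the triples of the remaining $\frac32d$ critical points satisfy (\ref{surface}). Each
such triple is a node, and this adds
$\frac13\cdot\frac16\left(\frac32d\right)^3=\frac3{16}d^3$.

The ingredients are classical. The idea of matching critical values is Chmutov's.
The functions $\varphi$ above are induced by isogenies of elliptic curves, like the
Latt\`es maps (see \cite{mil}), and symmetric powers of maps of $\pl$ are a standard
source of examples in complex dynamics (see \cite{ued}). Dessins d'enfants were
applied to $A_j$-singularities by Labs \cite{lab2}. The advantage of the symmetric
power is that one can separate the variables using a rational function, with its
$2d-2$ critical points, while the degree of the hypersurface remains $d$.

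The article is organized as follows. In \S\ref{pencil} we construct the pencil,
describe the singular points of its members and state the results. Theorems
\ref{main}, \ref{three} and \ref{aj} are proved in \S\ref{pmain}, \S\ref{pthree} and
\S\ref{paj}. The rational functions we need are obtained in Appendix \ref{rational}
from Riemann's existence theorem, which is the only outside result on which the three
theorems depend. Appendix \ref{count} contains two elementary counts.

\section{The pencil attached to a rational function}
\label{pencil}
Let $V_n$ be the space of polynomials of degree at most $n$ in one variable $x$. We
identify $\PP^n=\PP(V_n)$ with the set of effective divisors $D=x_1+\cdots+x_n$ on
$\pl$. A polynomial $q\neq0$ corresponds to its divisor of zeros, in which $\infty$ is
counted $n-\deg q$ times. For $a\in\pl$ the divisors containing $a$ form a hyperplane
$H_a$. If $a\neq\infty$, its equation is $q(a)=0$.

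Let $\varphi$ be a rational function of degree $d\geq 2$ on $\pl$, and let $Z$ and $P$
be the sets of its zeros and poles. Put
\[
U=\PP^n-\bigcup_{a\in Z\cup P}H_a,\qquad
\Phi:U\rightarrow\C^*,\quad \Phi(x_1+\cdots+x_n)=\varphi(x_1)\cdots\varphi(x_n).
\]
These objects do not depend on the coordinate $x$, which we choose so that
$\infty\notin Z\cup P$. Then $\varphi=\lambda\prod_{a\in Z\cup P}(x-a)^{m_a}$, where
$\lambda\in\C^*$ and $\sum m_a=0$. For $q=q_0\prod_{i=1}^n(x-x_i)$ the factors $q_0$
and the signs cancel in the product $\prod q(a)^{m_a}$, and we get
\begin{equation}
\label{norm}
\Phi(q)=\lambda^n\prod_{a\in Z\cup P}q(a)^{m_a}=\frac{F(q)}{G(q)},
\end{equation}
\[
F(q)=\lambda^n\prod_{a\in Z}q(a)^{m_a},\qquad G(q)=\prod_{b\in P}q(b)^{-m_b}.
\]
By continuity (\ref{norm}) holds on all of $U$. The forms $F$ and $G$ on $V_n$ have
degree $d$ and no common factor. Therefore
\[
X_c=X_c(\varphi)=\{F-cG=0\}\subset\PP^n,\qquad c\in\C^*,
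\]
is a hypersurface of degree $d$. By a singular point of $X_c$ we mean a point at which
$F-cG$ vanishes together with its differential. If $n\geq3$ and there are finitely many
such points, then $X_c$ is reduced and irreducible.

The following two lemmas describe $X_c$ outside $U$ and inside $U$.

\begin{lem}
\label{base}
Suppose that the poles of $\varphi$ are simple, and let $D\in X_c-U$. Let
$a_1,\ldots,a_s$ be the distinct zeros and $b_1,\ldots,b_t$ the distinct poles of
$\varphi$ which occur in $D$. Then $s,t\geq 1$ and $s+t\leq n$, and near $D$ the
equation of $X_c$ is
\begin{equation}
\label{local}
u_1^{m_{a_1}}\cdots u_s^{m_{a_s}}=v_1\cdots v_t,
\end{equation}
where $u_1,\ldots,u_s,v_1,\ldots,v_t$ are part of a system of holomorphic coordinates
centered at $D$.
\end{lem}
\begin{proof}
One of the forms $F$, $G$ vanishes at $D$ because $D\notin U$. Since $c\neq 0$, both
vanish, and so $s,t\geq1$. We have $s+t\leq\deg D=n$. Take $y\in\C$ outside the support
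of $D$. The evaluations at $n+1$ or fewer distinct points are linearly independent
forms on $V_n$. Hence
\[
u_i=\frac{q(a_i)}{q(y)},\qquad v_i=\frac{q(b_i)}{q(y)}
\]
are part of a system of affine coordinates on $\PP^n-H_y$ centered at $D$. The other
linear factors of $F$ and $G$ do not vanish at $D$. So the equation of $X_c$ is
$\prod u_i^{m_{a_i}}=h\,v_1\cdots v_t$ with $h$ holomorphic and $h(D)\neq0$. It remains
to replace the coordinate $v_1$ by $hv_1$.
\end{proof}

Let $e(y)$ be the local degree of $\varphi$ at $y\in\pl$. The point $y$ is critical if
$e(y)\geq2$, and we call it a simple critical point if $e(y)=2$. The form
$d\varphi/\varphi$ has a simple pole with residue $m_a$ at each $a\in Z\cup P$, it has no
other poles, and its divisor of zeros is
\[
R=\sum_{y\notin Z\cup P}(e(y)-1)\,y .
\]

\begin{lem}
\label{crit}
A divisor $D\in U$ is a singular point of $X_c$ if and only if $\Phi(D)=c$ and
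$D\leq R$. If in addition $D=x_1+\cdots+x_n$ consists of $n$ distinct points, then in
suitable coordinates centered at $D$ the equation of $X_c$ is
\begin{equation}
\label{brieskorn}
w_1^{e(x_1)}+\cdots+w_n^{e(x_n)}=0 .
\end{equation}
\end{lem}
\begin{proof}
In $U$ the equation of $X_c$ is $\Phi=c$. So we have to prove that $D$ is a critical
point of $\Phi$ exactly when $D\leq R$. Choose the coordinate $x$ so that $\infty$ lies
neither in $Z\cup P$ nor in the support $|D|$, and let $q$ be a polynomial with
divisor $D$. For $r\in V_n$ the function $r/q$ has its poles in $|D|$. By (\ref{norm})
and the residue theorem,
\begin{equation}
\label{residue}
\frac{d}{d\epsilon}\Big|_{\epsilon=0}\log\Phi(q+\epsilon r)
=\sum_{a\in Z\cup P}m_a\frac{r(a)}{q(a)}
=-\sum_{y\in|D|}\operatorname{Res}_y\left(\frac rq\,\frac{d\varphi}{\varphi}\right).
\end{equation}
If $D\leq R$, the form on the right is holomorphic at the points of $|D|$, and
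(\ref{residue}) vanishes for all $r$. If $D\not\leq R$, some point $y$ has multiplicity
at least $e(y)$ in $D$. Then $r=q/(x-y)^{e(y)}$ belongs to $V_n$. For this $r$ the form
has a pole of order exactly one at $y$ and no other pole in $|D|$, and so
(\ref{residue}) does not vanish. This proves the first statement.

If the $x_i$ are distinct, the map $(\pl)^n\rightarrow\PP^n$ is a local biholomorphism at
$(x_1,\ldots,x_n)$. Near $x_i$ there is a coordinate $w_i$ on $\pl$ in which
$\varphi=\varphi(x_i)\exp(w_i^{e(x_i)})$. Then $\Phi=c\,\exp(\sum w_i^{e(x_i)})$, and
(\ref{brieskorn}) follows.
\end{proof}

We can now state the main theorem.

\begin{theo}
\label{main}
For every $d\geq 3$ there is a nodal surface of degree $d$ in $\PP^3$ with exactly
\[
N_3(d)=
\begin{cases}
\frac1{16}(7d^3-23d^2+33d-17) & \text{if $d$ is odd,}\\[4pt]
\frac1{16}(7d^3-22d^2+40d-32) & \text{if $d$ is even}
\end{cases}
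\]
nodes.
\end{theo}

Other choices of the critical values of $\varphi$ lead to the next two results.

\begin{theo}
\label{three}
For every $d\geq 3$ there is a nodal hypersurface of degree $d$ in $\PP^4$ with exactly
\[
N_4(d)=\binom d2^2+\frac14\left(\binom{2d-2}{4}+\binom{d-1}{2}
+2\fl{\frac{d-1}2}\right)
\]
nodes.
\end{theo}

\begin{theo}
\label{aj}
Fix $j\geq2$. For every $d\geq 2j+12$ there is a surface of degree $d$ in $\PP^3$ all of
whose singular points are of type $A_j$, and whose number of singular points is
\[
\frac{9}{16(j+1)}\,d^3+O(d^2).
\]
For $j=3$ the same holds with $\frac5{32}d^3+O(d^2)$ singular points.
\end{theo}

The coefficient $\frac9{16(j+1)}$ is larger than Labs' coefficient
$\frac{3j+2}{6j(j+1)}$ precisely when $j\geq6$. For $j=3$ we have
$\frac5{32}>\frac{11}{72}$.

\begin{cor}
\label{records}
The maximal numbers of nodes have the following properties.
\begin{enumerate}
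\item
$\displaystyle \frac7{16}\leq\liminf_{d\to\infty}\frac{\mu_3(d)}{d^3}\leq
\limsup_{d\to\infty}\frac{\mu_3(d)}{d^3}\leq\frac49$;
\item
$\displaystyle \liminf_{d\to\infty}\frac{\mu_4(d)}{d^4}\geq\frac5{12}$;
\item
for every $d\geq10$ the number $N_3(d)$, and hence $\mu_3(d)$, is strictly larger than
the right hand side of (\ref{chmutov}).
\end{enumerate}
\end{cor}
\begin{proof}
The first statement follows from Theorem \ref{main} and (\ref{miyaoka}). The second
follows from Theorem \ref{three}, since $N_4(d)=(\frac14+\frac16)d^4+O(d^3)$. For the
third put $k=\fl{(d-1)/2}$. The formula of Theorem \ref{main} can be written as
\begin{equation}
\label{nk}
N_3(d)=\fl{\frac d2}\binom d2+k\,\theta,\qquad
\theta=
\begin{cases}
\frac12(3k^2-3k+2) & \text{if } d=2k+1,\\[2pt]
\frac12(3k^2+1) & \text{if } d=2k+2.
\end{cases}
\end{equation}
We have $\lceil(d-1)(d-2)/3\rceil\leq(d^2-3d+3)/3$. The difference
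$\theta-(d^2-3d+3)/3$ equals $(k-1)(k-4)/6$ for odd $d$ and $(k^2-4k+1)/6$ for even $d$.
In both cases it is positive when $d\geq10$.
\end{proof}

The first values are listed below. We omit $d=10$ and $d=12$, where the surfaces of
Barth and Sarti have more nodes than ours.
\begin{center}
\small
\begin{tabular}{c|ccccccccc}
$d$ & 11 & 13 & 14 & 15 & 16 & 17 & 18 & 19 & 20\\ \hline
bound (\ref{chmutov}) & 425 & 732 & 949 & 1162 & 1450 & 1728 & 2105 & 2457 & 2926\\
$N_3(d)$ & 430 & 744 & 964 & 1183 & 1478 & 1768 & 2149 & 2520 & 2998
\end{tabular}
\end{center}

\section{Proof of Theorem \ref{main}}
\label{pmain}
In this section and the next one we write
\[
d-1=2k+\varepsilon,\qquad\varepsilon\in\{0,1\},
\]
so that $k=\fl{(d-1)/2}$ and $k+\varepsilon=\fl{d/2}$. Let $\omega=e^{2\pi i/3}$. By
\ref{four} there is a rational function $\varphi$ of degree $d$ whose critical points are
all simple and are distributed as follows:
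\begin{center}
\begin{tabular}{c|cccc}
critical value & $0$ & $1$ & $\omega$ & $\omega^2$\\ \hline
number of critical points & $k+\varepsilon$ & $k+\varepsilon$ & $k$ & $k$
\end{tabular}
\end{center}
Thus $\varphi$ has $d$ simple poles and $\fl{d/2}$ double zeros, and one more simple zero
if $d$ is odd. We take $n=3$ and show that $X=X_1(\varphi)$ is the required surface.

First let $D\in X-U$, and apply Lemma \ref{base}. If $t=1$, then (\ref{local}) defines a
smooth surface. Otherwise $t=2$ and $s=1$, so $D=a+b_1+b_2$, where $a$ is a zero and
$b_1\neq b_2$ are poles. Every divisor of this form lies on $X$, and the equation of $X$
near it is
\[
u^{m_a}=v_1v_2 .
\]
This is a smooth point if $m_a=1$ and a node if $m_a=2$. Hence the singular points of $X$
outside $U$ are nodes, and their number is
\begin{equation}
\label{outside}
\fl{\frac d2}\binom d2 .
\end{equation}

Now we look at $X\cap U$. The divisor $R$ consists of the $3k+\varepsilon$ critical points
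over $1,\omega,\omega^2$, each with multiplicity one. By Lemma \ref{crit} the singular
points of $X\cap U$ are the sums $x_1+x_2+x_3$ of three distinct points of $R$ such that
$\varphi(x_1)\varphi(x_2)\varphi(x_3)=1$. At each of them (\ref{brieskorn}) reads
$w_1^2+w_2^2+w_3^2=0$, so they are nodes. By \ref{triples} their number is
\begin{equation}
\label{inside}
\frac13\left(\binom{3k+\varepsilon}{3}+2k\right)=
\begin{cases}
\frac12k(3k^2-3k+2) & \text{if }\varepsilon=0,\\[2pt]
\frac12k(3k^2+1) & \text{if }\varepsilon=1.
\end{cases}
\end{equation}
We have found all the singular points of $X$. The sum of (\ref{outside}) and
(\ref{inside}) is the expression (\ref{nk}) for $N_3(d)$.\qed

\medskip
As an illustration, for $d=3$ one can take $\varphi=3x^2/(2x^3+1)$, whose critical points
are $0,1,\omega,\omega^2$. In the elementary symmetric functions $e_1,e_2,e_3$ of
$x_1,x_2,x_3$ the surface $X$ is
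\[
2e_1^3+4e_2^3-6e_1e_2(2e_3+1)+(e_3-1)^2(8e_3+1)=0 .
\]
This is Cayley's cubic. Its three nodes outside $U$ are $(\tau,\tau^2,0)$ with
$2\tau^3=1$, and its node in $U$ is $(0,0,1)$.

No other choice of $\varphi$ and $c$ gives a larger coefficient than $\frac7{16}$. Indeed,
suppose that $X_c(\varphi)\subset\PP^3$ has finitely many singular points. If $a$ is a
multiple zero and $b$ is a multiple pole, then $X_c$ is singular along the line
$H_a\cap H_b$. So, after replacing $(\varphi,c)$ by $(1/\varphi,1/c)$ if necessary, we may
assume that the poles are simple. Let $z\leq\frac d2$ be the number of multiple zeros. The
support of $R$ has at most $2d-z$ points, and at most $\frac d2$ of them lie in one fiber
of $\varphi$. Two points of a singular divisor in $U$ determine the fiber of the third,
and only $O(d^2)$ of these divisors have a repeated point. By the two lemmas, the number
of singular points is therefore at most
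\[
\frac{zd^2}{2}+\frac16(2d-z)^2\,\frac d2+O(d^2).
\]
The main term increases with $z$ and equals $\frac7{16}d^3$ at $z=\frac d2$.

\section{Proof of Theorem \ref{three}}
\label{pthree}
By \ref{four} there is a rational function $\varphi$ of degree $d$ whose critical points
are all simple and are distributed as follows:
\begin{center}
\begin{tabular}{c|cccc}
critical value & $1$ & $i$ & $-1$ & $-i$\\ \hline
number of critical points & $k+\varepsilon$ & $k+\varepsilon$ & $k$ & $k$
\end{tabular}
\end{center}
It has $d$ simple zeros and $d$ simple poles. We take $n=4$ and $X=X_{-1}(\varphi)$.

At a point of $X-U$ the equation (\ref{local}) is $u_1\cdots u_s=v_1\cdots v_t$ with
$s+t\leq4$. It defines a smooth hypersurface if $s=1$ or $t=1$. In the remaining case
$s=t=2$ we get the node $u_1u_2=v_1v_2$. So the singular points of $X$ outside $U$ are the
$\binom d2^2$ divisors formed by two distinct zeros and two distinct poles, and all of them
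are nodes.

The divisor $R$ consists of the $2d-2$ critical points, each with multiplicity one. By
Lemma \ref{crit} the singular points of $X\cap U$ are nodes, and they correspond to the
sets of four critical points whose values have product $-1$. By \ref{quadruples} there are
\[
\frac14\left(\binom{2d-2}{4}+\binom{d-1}{2}+2k\right)
\]
such sets. The total is $N_4(d)$.\qed

\medskip
For $d=3$ we obtain $9+1=10$ nodes, so $X$ is the Segre cubic.

\section{Proof of Theorem \ref{aj}}
\label{paj}
Put $p=j+1$ and $r=\fl{(d-10)/(2p)}\geq 1$. Let $\varphi$ be the function of degree $d$
given by \ref{rings}, with
\[
(z,y,w)=(2r,\ pr+5,\ r).
\]
Its poles are simple, and its nonzero critical values are prime numbers. We take $n=3$ and
$X=X_{12}(\varphi)$.

As in \S\ref{pmain}, the singular points of $X$ outside $U$ are the divisors $a+b_1+b_2$,
where $a$ is a multiple zero and $b_1\neq b_2$ are poles. The local equation is
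$u^p=v_1v_2$, so these are $z\binom d2$ points of type $A_j$.

Let $D=x_1+x_2+x_3$ be a singular point of $X\cap U$. By Lemma \ref{crit} the numbers
$\varphi(x_i)$ are three primes with product $12$, so we may assume that they are $2,2,3$.
The critical points over $2$ have multiplicity one in $R$, and therefore $x_1\neq x_2$.
Conversely, any two distinct critical points over $2$ and any critical point over $3$ form
a singular point of $X$. The equation (\ref{brieskorn}) at such a point is
$w_1^2+w_2^2+w_3^p=0$. Thus all singular points of $X$ are of type $A_j$, and their number is
\[
z\binom d2+w\binom y2=\frac{d^3}{2p}+\frac{d^3}{16p}+O(d^2)=\frac{9d^3}{16p}+O(d^2).
\]

For $j=3$ we use instead the second part of \ref{rings}, with $r=\fl{(d-6)/4}$ and
$(z,y,w)=(r,\,2r+3,\,r+1)$. The same count gives
$\frac18d^3+\frac1{32}d^3+O(d^2)=\frac5{32}d^3+O(d^2)$.\qed

\appendix
\section{Rational functions with prescribed critical values}
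\label{rational}
For a permutation $\sigma$ of $d$ letters, let $\nu(\sigma)$ be $d$ minus the number of its
cycles, fixed points included. We call a sequence $(\sigma_1,\ldots,\sigma_m)$ of such
permutations a spherical system of degree $d$ if it generates a transitive group and
\[
\sigma_1\cdots\sigma_m=1,\qquad \nu(\sigma_1)+\cdots+\nu(\sigma_m)=2d-2 .
\]
The following statement is Riemann's existence theorem (see \cite{lazv}, Chapter 1). The
condition on the $\nu(\sigma_i)$ says, by the Riemann--Hurwitz formula, that the covering
surface has genus zero.

\begin{app}
\label{riemann}
Let $(\sigma_1,\ldots,\sigma_m)$ be a spherical system of degree $d$, and let
$c_1,\ldots,c_m\in\pl$ be distinct. Then there is a rational function of degree $d$ which
has no critical values outside $\{c_1,\ldots,c_m\}$, and whose local degrees at the points
over $c_i$ are the lengths of the cycles of $\sigma_i$.
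\end{app}

\begin{app}
\label{four}
Let $d\geq3$, and let $c_1,c_2,c_3,c_4\in\pl$ be distinct. There is a rational function of
degree $d$ which has $\fl{d/2}$ simple critical points over each of $c_1,c_2$, has
$\fl{(d-1)/2}$ simple critical points over each of $c_3,c_4$, and has no other critical
points.
\end{app}
\begin{proof}
Consider the involutions $\sigma(a)=1-a$ and $\tau(a)=-a$ of $\Z/d\Z$. If $d$ is odd, each
has one fixed point. If $d$ is even, $\sigma$ has none and $\tau$ has two. So they are
products of $\fl{d/2}$ and of $\fl{(d-1)/2}$ disjoint transpositions, and
$\nu(\sigma)+\nu(\tau)=d-1$. They generate a transitive group, because $\sigma\tau(a)=a+1$.
Hence $(\sigma,\sigma,\tau,\tau)$ is a spherical system, and \ref{riemann} applies.
\end{proof}

The rest of this appendix is needed only for Theorem \ref{aj}. Let $p\geq3$. We say that a
rational function has type $(z,y,w)$ if:
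\begin{enumerate}
\item each of its critical values is either $0$ or a prime number;
\item it has exactly $z$ critical points over $0$, all of local degree $p$;
\item it has exactly $y$ critical points over $2$, all simple;
\item it has exactly $w$ critical points over $3$, all of local degree $p$.
\end{enumerate}

\begin{app}
\label{rings}
Let $r\geq1$. For every $d\geq 2pr+10$ there is a rational function of degree $d$ and type
$(2r,\,pr+5,\,r)$. If $p=4$, then for every $d\geq 4r+6$ there is one of degree $d$ and type
$(r,\,2r+3,\,r+1)$.
\end{app}
\begin{proof}
We use two operations which turn spherical systems into spherical systems.

The first shortens a cycle. For $1\leq l<L$ we have
\[
(1\ 2\ \ldots\ L)=(1\ 2\ \ldots\ l)\,(l\ \ l+1)\cdots(L-1\ \ L).
\]
So we may replace a cycle of length $L$ in some $\sigma_i$ by a cycle of length $l$ and
$L-l$ fixed points, and insert $L-l$ transpositions after $\sigma_i$ as new members of the
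system. The product and the sum of the numbers $\nu$ do not change, and the new group contains
the old one. The second operation raises the degree from $d$ to $d+1$. It consists in
appending two copies of the transposition $(d\ \ d+1)$.

A connected graph with $e$ edges embedded in the sphere defines a spherical system
$(\sigma_1,\sigma_2,\sigma_3)$ of degree $2e$ on the set of its half-edges (see \cite{lazv},Chapter 1). Here $\sigma_1$ rotates the half-edges around each vertex, $\sigma_2$ exchanges
the two halves of each edge, and $\sigma_3=(\sigma_1\sigma_2)^{-1}$. The lengths of the
cycles of $\sigma_1$ and $\sigma_3$ are the degrees of the vertices and of the faces.

Suppose that we have selected $z$ vertices and $w$ faces, each of degree at least $p$.
Shorten the corresponding cycles to length $p$, shorten all other cycles of $\sigma_1$ and
$\sigma_3$ to length one, and raise the degree to $d$. Apply \ref{riemann}, assigning the
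values $0,2,3$ to the three original members, and distinct primes greater than $3$ to the
new transpositions. We obtain a function of type $(z,e,w)$ in every degree $d\geq2e$.

It remains to draw the graphs. Take concentric circles $C_0,\ldots,C_{r+1}$ with two
vertices on each. Join every circle to the next one by a single edge. On each $C_i$,
$1\leq i\leq r$, let the two joining edges end at different vertices if $p$ is odd, and at
the same vertex if $p$ is even. The vertices of $C_i$ then have degrees $3,3$ in the first
case and $4,2$ in the second. Raise both degrees to $p$ by attaching small loops with
disjoint interiors in the face between $C_i$ and $C_{i+1}$. This takes $p-3$ loops in either
case, and the degree of that face grows from $6$ to $p+3$. The resulting graph has
\[
e=2(r+2)+(r+1)+r(p-3)=pr+5
\]
edges. We select the $2r$ vertices on $C_1,\ldots,C_r$ and the $r$ faces just described.

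For $p=4$ take instead one vertex on each circle and no small loops. Then $e=2r+3$. The $r$
vertices on $C_1,\ldots,C_r$ and the $r+1$ faces between consecutive circles all have degree
$4$.
\end{proof}

\section{Counting products of roots of unity}
\label{count}
Let $\Sigma$ be a finite set, and let $v$ be a function on $\Sigma$ whose values are $n$-th
roots of unity. For an $n$-th root of unity $c$, denote by $M(c)$ the number of $n$-element
subsets $I\subset\Sigma$ with $\prod_{x\in I}v(x)=c$. Orthogonality of characters gives
\begin{equation}
\label{characters}
M(c)=\frac1n\sum_{l=0}^{n-1}c^{-l}\gamma_l,
\end{equation}
where $\gamma_l$ is the coefficient of $T^n$ in $g_l(T)=\prod_{x\in\Sigma}(1+v(x)^lT)$. Below
$\varepsilon\in\{0,1\}$.

\begin{app}
\label{triples}
Let $n=3$, and let $v$ take the values $1,\omega,\omega^2$ respectively $k+\varepsilon,k,k$
times. Then
\[
M(1)=\frac13\left(\binom{3k+\varepsilon}{3}+2k\right).
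\]
\end{app}
\begin{proof}
We have $g_0=(1+T)^{3k+\varepsilon}$ and $g_1=g_2=(1+T)^\varepsilon(1+T^3)^k$. Hence
$\gamma_0=\binom{3k+\varepsilon}3$ and $\gamma_1=\gamma_2=k$. Now apply (\ref{characters}).
\end{proof}

\begin{app}
\label{quadruples}
Let $n=4$, and let $v$ take the values $1,i,-1,-i$ respectively
$k+\varepsilon,k+\varepsilon,k,k$ times. Then
\[
M(-1)=\frac14\left(\binom{4k+2\varepsilon}{4}+\binom{2k+\varepsilon}{2}+2k\right).
\]
\end{app}
\begin{proof}
We have $g_0=(1+T)^{4k+2\varepsilon}$ and $g_2=(1-T^2)^{2k+\varepsilon}$, so
$\gamma_0=\binom{4k+2\varepsilon}4$ and $\gamma_2=\binom{2k+\varepsilon}2$. The polynomials
$g_1$ and $g_3$ are $(1+T)^\varepsilon(1\pm iT)^\varepsilon(1-T^4)^k$, so
$\gamma_1=\gamma_3=-k$. Now apply (\ref{characters}) with $c=-1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{bar} W.~Barth, Two projective surfaces with many nodes, admitting the symmetries of
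the icosahedron, J. Algebraic Geom. 5 (1996), 173--186.

\bibitem{bea} A.~Beauville, Sur le nombre maximum de points doubles d'une surface dans
$\PP^3$ ($\mu(5)=31$), in: Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers 1979, Sijthoff
\& Noordhoff, 1980, 207--215.

\bibitem{chm} S.~V.~Chmutov, Examples of projective surfaces with many singularities,
J. Algebraic Geom. 1 (1992), 191--196.

\bibitem{esc} J.~G.~Escudero, On a family of complex algebraic surfaces of degree $3n$,
C. R. Math. Acad. Sci. Paris 351 (2013), 699--702.

\bibitem{jaru} D.~B.~Jaffe and D.~Ruberman, A sextic surface cannot have 66 nodes,
J. Algebraic Geom. 6 (1997), 151--168.

\bibitem{lab1} O.~Labs, Hypersurfaces with many singularities, Dissertation, Johannes
Gutenberg-Universit\"at Mainz, 2005.

\bibitem{lab2} O.~Labs, Dessins d'enfants and hypersurfaces with many $A_j$-singularities,
J. London Math. Soc. (2) 74 (2006), 607--622.

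\bibitem{lazv} S.~K.~Lando and A.~K.~Zvonkin, Graphs on surfaces and their applications,
Encyclopaedia Math. Sci. 141, Springer, 2004.

\bibitem{mil} J.~Milnor, On Latt\`es maps, in: Dynamics on the Riemann sphere, Eur. Math.
Soc., 2006, 9--43.

\bibitem{miy} Y.~Miyaoka, The maximal number of quotient singularities on surfaces with
given numerical invariants, Math. Ann. 268 (1984), 159--171.

\bibitem{sar} A.~Sarti, Pencils of symmetric surfaces in $\PP_3$, J. Algebra 246 (2001),
429--452.

\bibitem{seg} B.~Segre, Sul massimo numero di nodi delle superficie algebriche, Atti Accad.
Ligure 10 (1952), 15--22.

\bibitem{ued} T.~Ueda, Fatou sets in complex dynamics on projective spaces, J. Math. Soc.
Japan 46 (1994), 545--555.

\bibitem{var} A.~N.~Varchenko, On semicontinuity of the spectrum and an upper estimate for
the number of singular points of a projective hypersurface, Soviet Math. Dokl. 27 (1983),
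735--739.
\end{thebibliography}
\end{document}
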